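\documentclass{IEEEtran}
\onecolumn
\usepackage[noadjust]{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usetikzlibrary{arrows,positioning}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rmd}{\,{\rm d}}

\begin{document}
\title{Strong Converse for One-Way Distillation of Entanglement\\
and Secret Key via a Semigroup Method on Types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Devetak--Winter rates for one-way distillation of entanglement and of secret key are strong converse rates for every finite-dimensional quantum state. If $R$ is the optimal rate, a protocol that extracts $\ln M$ nats from $n$ copies with fidelity $F$ must satisfy $\ln M\le nR+C\sqrt{nb}+4b$, where $b=6+\ln\frac1F$ and $C$ depends only on the state. Hence the fidelity decays exponentially above $R$, and the second-order term is $O(\sqrt n)$ at every fixed error below one. One step of the proof adapts the dominating semigroup that Liu developed for the Wyner--Ahlswede--K\"orner network. Using the transposition operator on type classes, we show that the regularized rate admits a dual bound by a sum of one-site observables. A dominating semigroup then converts any nonnegligible fidelity into an entropy bound, to which the dual bound applies.
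\end{abstract}

\section{Introduction}
\begin{figure}[h!]
\centering
\begin{tikzpicture}[minimum height=9mm,arw/.style={->,>=stealth'}]
\node[draw,rounded corners] (a) {~~Alice~~};
\node[draw,rounded corners] (b) [right=2.6cm of a] {~~Bob~~};
\node (A) [above=0.4cm of a] {$A^n$};
\node (B) [above=0.4cm of b] {$B^n$};
\node (x) [left=0.5cm of a] {$X$};
\node (y) [right=0.5cm of b] {$\hat X$};
\draw[arw] (A)--(a); \draw[arw] (B)--(b);
\draw[arw] (a)--(x); \draw[arw] (b)--(y);
\draw[arw] (a) to node[above=-2mm]{public $w$} (b);
\end{tikzpicture}
\caption{One-way distillation. An eavesdropper holds $E^n$ and reads $w$.}
\end{figure}

In one-way distillation \cite{bdsw,dw}, Alice, Bob and Eve hold the parts $A^n$, $B^n$ and $E^n$ of $n$ copies of a finite-dimensional state. After one public message $w$ from Alice, of any length, Alice and Bob should share a maximally entangled state or a secret key of size $M$. We write the state as a marginal of a pure state $\psi_{ABEZ}$, where nobody holds $Z$. For entanglement distillation only $\psi_{AB}$ matters, and we take $Z$ to be trivial. Devetak and Winter \cite{dw} showed that the optimal rates with fidelity tending to one are
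\begin{align}
D_\to&=\lim_{n\to\infty}\frac1n\sup\,\{S(B^n|W)-S(E^n|W)\},\label{e_D}\\
K_\to&=\lim_{n\to\infty}\frac1n\sup\,\{I(X;B^n|W)-I(X;E^n|W)\}.\label{e_K}
\end{align}
The suprema are over measurements of $A^n$, with classical outcome $W$ in \eqref{e_D} and $(X,W)$ in \eqref{e_K}. The converse in \cite{dw} is a weak one. It allows the possibility that higher rates are achievable with fidelity $0.99$, say. The \emph{strong converse} is the assertion that the fidelity tends to zero at every higher rate. To our knowledge it has remained open for general states, in both problems.

The Rains bound and the relative entropy of entanglement are known strong converse rates (see \cite{rains,tww,wtb}). They meet \eqref{e_D} and \eqref{e_K} for special states, such as pure states, but not in general. Quantum reverse hypercontractivity \cite{bdr} smooths tests relative to product states, whereas Alice's measurement can leave the $n$ sites entangled. For \emph{channels}, Morgan and Winter \cite{mw} proved a ``pretty strong'' converse in the degradable case, and Tomamichel \cite{tom} proved a strong converse for stabilizer codes over Pauli channels. The closest work is that of Beigi and Tomamichel \cite{bt}, who recently obtained an exponential strong converse for the quantum capacity of general channels from a quantum blowing-up lemma and a low-degree polynomial approximation.

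The channel theorem does not settle the problem for states. If $\psi_{AB}$ arises by sending half of a pure state through a channel, the theorem shows that the capacity of this channel is a strong converse rate. This is tight for Bell-diagonal states \cite{bdsw}, but it is already loose for pure states that are not maximally entangled. The reason is that a channel code may use any input. In distillation, the states that Alice prepares by measuring must average to a given tensor power. Even if a few of her outcomes are very good, it is not clear that they can be completed to a measurement in which almost all outcomes are good.

In this paper we prove, for every state and for $R=D_\to$ or $R=K_\to$, that
\begin{align}
\ln M\le nR+O\Big(\sqrt{n\big(1+\ln\tfrac1F\big)}+\ln\tfrac1F\Big),\label{e_intro}
\end{align}
where $F$ is the fidelity. Our dominating semigroup is modeled on the one in Liu's converse for the Wyner--Ahlswede--K\"orner network \cite{liu}, which builds on \cite{lhv}. There, an entropic quantity is single-letterized on type classes and replaced by its functional dual. The decoding set is then smoothed by one positive operator, which dominates a whole family of transposition semigroups and multiplies mass by only $e^{O(nt)}$. Reverse hypercontractivity turns the probability of success into a logarithmic quantity at a further price of order $1/t$, and $t=1/\sqrt n$ balances the two costs.

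Our proof has a similar structure, but each part takes a different form. The dominated family now consists of unitary groups, and an interpolation inequality (Proposition~\ref{p_int}) plays the role of reverse hypercontractivity. The main difficulty is the single-letterization, because \eqref{e_D} and \eqref{e_K} are regularized. Lemma~\ref{l_sl} shows that the constraint of averaging to a tensor power can be replaced, without loss, by a constraint on the average one-site marginal. Its proof uses the transposition operator on type classes, and it supplies the completion of measurements mentioned above.

\emph{Notation.} Logarithms are natural, $S$ is the von Neumann entropy, and the fidelity of two states is $\|\sqrt\sigma\sqrt\tau\|_1^2$. For a vector $v$, not necessarily normalized, $v_Y$ is the marginal of $|v\rangle\langle v|$ on $Y$. A \emph{site} is one copy of $BEZ$. Put $\rho:=\psi_{BEZ}$, let $\cS$ be its support, $P$ the projector onto $\cS$, and $d:=\dim\cS$. For a one-site operator $H$, let $H_n$ be the sum of its copies on $n$ sites. Put $N_n:=(I-P)_n$. For a unit vector $v$, let $\bar v$ be the average of its one-site marginals, so that $\langle v|H_n|v\rangle=n\Tr\bar vH$.

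\section{Main Results}\label{s_main}
\subsection{Distillation from States}
In an \emph{entanglement protocol}, Alice applies an instrument with Kraus operators $K_w\colon A^n\to X$, where $\dim X=M$, and announces $w$. (Labeling each Kraus operator separately loses nothing, since Bob may ignore part of $w$.) Bob applies a channel $B^n\to\hat X$ depending on $w$. Then $F$ is the fidelity of the output with the maximally entangled state $\Phi_M$.

In a \emph{key protocol}, Alice measures a POVM $(\Gamma_{k,w})$, where $k\in\{1,\dots,M\}$, and announces $w$. Bob measures a POVM $(\Xi_{k'|w})_{k'}$. Then $F$ is the largest fidelity of the resulting state of $(k,k',w,E^n)$ with a state of the form $\frac1M\sum_k|kk\rangle\langle kk|\otimes\sigma_{WE^n}$.

We treat the two problems together by means of vectors on $n$ sites and a finite-dimensional reference $X\tilde X$.
\begin{itemize}
\item For entanglement, $\tilde X$ is trivial, every vector is called \emph{admissible}, and $\cY:=\{E^n\}$.
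\item For key, $\tilde X=X'A'$, where $X'$ is a copy of $X$. The \emph{admissible} vectors are those of the form $\sum_x|x\rangle_X|x\rangle_{X'}|v_x\rangle$, and $\cY:=\{E^n,\ \tilde XE^nZ^n\}$.
\end{itemize}
Admissibility is preserved by tensor products and by operators acting on the sites. For an admissible unit vector $v$ define
\begin{align}
J(v):=\sum_{Y\in\cY}S(X|Y)_v=-\sum_{Y\in\cY}S(X|Y^c)_v,\label{e_J}
\end{align}
where $Y^c$ denotes everything outside $XY$. The two sums agree because $v$ is pure. Thus $J=S(B^n)-S(E^n)$ for entanglement, and $J=I(X;B^n)-I(X;E^n)$ with classical $X$ for key.

Call an admissible vector $\chi$ \emph{$M$-ideal} if $\|\chi\|\le1$ and there are operators $G_Y\ge0$ with
\begin{align}
\chi_{XY}\le I_X\otimes G_Y\quad(Y\in\cY),\qquad \prod_{Y\in\cY}\Tr G_Y\le\frac1M.\label{e_ideal}
\end{align}
Its sites need not lie in $\cS^{\otimes n}$. Call a Hermitian operator $H=PHP$ a \emph{majorant} if
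\begin{align}
J(v)\le\langle v|H_n|v\rangle\label{e_dual}
\end{align}
for all $n$ and all admissible unit vectors $v$ with sites in $\cS^{\otimes n}$. For an interval $\mathcal I$, let $P_{\mathcal I}$ be the product of $P^{\otimes n}$ and the spectral projector of $H_n$ on $\mathcal I$; these two commute. Our converse rests on the following estimate for one window of values of $H_n$.

\begin{lem}\label{l_win}
For each majorant $H$ there is a constant $g\ge\|H\|$ such that, for all $n$, all $M$-ideal $\chi$, all $y\in\mathbb R$ and all $t\in(0,1)$,
\begin{align}
\big\|P_{[y-1/t,\,y+1/t]}\,\chi\big\|^2\le\exp\Big(\frac52-\frac t4(\ln M-y)+gt^2n\Big).
\end{align}
\end{lem}

Choosing the best majorant and summing over windows gives the main result.

\begin{thm}\label{t_main}
Fix $\psi$. Let $R=D_\to$ for entanglement protocols and $R=K_\to$ for key protocols. There is $C>0$ such that, for every $n$, every protocol of size $M$ and fidelity $F$ on $n$ copies satisfies
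\begin{align}
\ln M\le nR+C\sqrt{nb}+4b,\qquad b:=6+\ln\frac1F.\label{e_main}
\end{align}
In particular, if $\ln M\ge n(R+\delta)$ with $\delta>0$, then
\begin{align}
F\le\exp\Big(6-n\min\Big\{\frac{\delta^2}{4C^2},\frac\delta8\Big\}\Big).\label{e_exp}
\end{align}
\end{thm}

The bound \eqref{e_exp} follows from \eqref{e_main}, because one of $C\sqrt{nb}$ and $4b$ must be at least $n\delta/2$.

\begin{rem}
The orders $\sqrt n$ in \eqref{e_main} and $\delta^2$ in \eqref{e_exp} cannot be improved in general. For a pure state with unequal nonzero Schmidt coefficients, measuring the type \cite{bbps} yields $nR+\sqrt n$ nats with probability bounded away from zero. For small $\delta$ it yields $n(R+\delta)$ nats with probability $e^{-O(n\delta^2)}$.
\end{rem}

\begin{rem}
If the keys differ with probability at most $\epsilon_1$, and Alice's key is within trace distance $\epsilon_2$ of being uniform and independent of $(w,E^n)$, then $F\ge(1-\epsilon_1-\epsilon_2)^2$ whenever $\epsilon_1+\epsilon_2<1$. So the theorem covers all such pairs of error and secrecy parameters.
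\end{rem}

\subsection{Channels}
Let $\cS\subseteq B\otimes E$ now be the range of a Stinespring isometry of a channel, with $Z$ trivial. A protocol for $n$ uses of the channel, with free forward public communication, is a protocol as above in which Alice may replace $\psi^{\otimes n}$ by any pure state of her own system and $\cS^{\otimes n}$.

\begin{thm}\label{t_ch}
For every finite-dimensional channel, \eqref{e_main} holds with $R$ equal to the quantum capacity for entanglement protocols, and to the private capacity for key protocols.
\end{thm}

This is a by-product and does not use Lemma~\ref{l_sl}. For the quantum capacity it is a quantitative form of the strong converse in \cite{bt}.

\section{Basic Properties of the Regularized Expression}
The function $J$ is additive under tensor products and invariant under permutations of the sites. It satisfies $|J|\le nc_0$, where $c_0:=\ln(\dim B\cdot\dim E)$. For a state $\sigma$ on $\cS^{\otimes n}$ define
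\begin{align}
f_n(\sigma):=\sup\sum_wp_wJ(v_w),
\end{align}
where the supremum is over finite ensembles of admissible unit vectors whose marginals on the sites average to $\sigma$. Then $f_n$ is concave and permutation invariant, $|f_n|\le nc_0$, and $f_{n+m}(\sigma\otimes\tau)\ge f_n(\sigma)+f_m(\tau)$. By Fekete's lemma, for each state $\sigma$ on $\cS$ we may define
\begin{align}
\phi(\sigma):=\lim_{n\to\infty}\frac1nf_n(\sigma^{\otimes n})=\sup_n\frac1nf_n(\sigma^{\otimes n}).
\end{align}

\begin{prop}\label{p_conc}
The function $\phi$ is concave, and $\phi(\rho)=R$.
\end{prop}
\begin{proof}
Since $A^n$ purifies $\rho^{\otimes n}$, the finite decompositions of $\rho^{\otimes n}$ into positive operators are exactly those obtained by measuring $A^n$ \cite{hjw}. Hence $f_n(\rho^{\otimes n})$ is the supremum in \eqref{e_D} or \eqref{e_K}, and $\phi(\rho)=R$.

Let $\sigma=\alpha\sigma_1+(1-\alpha)\sigma_2$. Then $\sigma^{\otimes n}$ is a mixture of permutations of the states $\sigma_1^{\otimes k}\otimes\sigma_2^{\otimes(n-k)}$, with $k$ binomial of mean $\alpha n$. For each $\epsilon>0$ there is $C_\epsilon$ such that $f_k(\sigma_i^{\otimes k})\ge k(\phi(\sigma_i)-\epsilon)-C_\epsilon$ for all $k$. Concavity and superadditivity give
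\[
f_n(\sigma^{\otimes n})\ge n\big(\alpha\phi(\sigma_1)+(1-\alpha)\phi(\sigma_2)-\epsilon\big)-2C_\epsilon.
\]
Divide by $n$, and let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

The next statement is the dual form of the rate. It shows that the gradient of $\phi$ controls all blocklengths at once.

\begin{prop}\label{p_dual}
There is a majorant $H$ with $\Tr\rho H=R$.
\end{prop}
\begin{proof}
The state $\rho$ has full rank on $\cS$, so it is a relative interior point of the domain of the concave function $\phi$. Hence there is a Hermitian $H$ on $\cS$ such that $\phi(\sigma)\le\Tr\sigma H$ for all $\sigma$, with equality at $\rho$. Extend $H$ by zero outside $\cS$.

Let $v$ be an admissible unit vector with sites in $\cS^{\otimes n}$. Choose an admissible unit vector $v'$ on one site, such that $\bar v'$ is diagonal in an eigenbasis of $\bar v$ and has distinct positive eigenvalues on $\cS$, ordered like those of $\bar v$. For every $j$, the vector $u:=v^{\otimes j}\otimes v'$ has an average marginal with $d$ distinct positive eigenvalues. Lemma~\ref{l_sl} below gives
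\[
jJ(v)-c_0\le J(u)\le(jn+1)\phi(\bar u)\le j\langle v|H_n|v\rangle+\|H\|.
\]
Dividing by $j$ and letting $j\to\infty$ proves \eqref{e_dual}.
\end{proof}

\section{Proof of the Converse}
\subsection{Overview}
\subsubsection{Ideal Vectors}
A protocol of fidelity $F$ provides ideal vectors whose overlap with the actual state is $\sqrt F$. Ideal vectors have large conditional min-entropies, but they need not lie in $\cS^{\otimes n}$, so \eqref{e_dual} does not apply to them. As in \cite{bt}, we return to $\cS^{\otimes n}$ by applying a function of $N_n$. We must also confine $H_n$ to a window.

\subsubsection{The Dominating Semigroup}
Both operations are built from the unitaries $e^{i(\alpha N_n+\beta H_n)}$. For small $\alpha$ and $\beta$, their effect on \eqref{e_ideal} is dominated by one positive map $\Lambda_{n,t}$, independent of $\alpha$ and $\beta$. Interpolation carries this bound from small $\alpha$ to the exact projector $P^{\otimes n}$. The total loss is of order $nt+\frac1t(1+\ln\frac1F)$, as in \cite{liu}.

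\subsubsection{Single-letterization}
Given one good vector on $\ell$ sites with average marginal $\sigma$, we must decompose a tensor power of $\sigma$ into good vectors. We take many copies of the vector and filter them into the lowest eigenspaces of the transposition operator on a few type classes. There, random shuffling erases all information except the type. The filter has low degree, so it changes entropies by only $o(n)$.

\subsection{Proof of Lemma~\ref{l_win}}
We use three facts proved in Section~\ref{s_app}. There are a constant $g\ge\|H\|$ and, for each $Y\in\cY$, a positive map $\Lambda_{n,t}$ on the operators on $Y$, with the first two properties below.
\begin{itemize}
\item {\bf Domination} \eqref{e_dom}. If $\chi_{XY}\le I\otimes G$, $|\alpha|\le\pi t$ and $|\beta|\le t$, then $(e^{i(\alpha N_n+\beta H_n)}\chi)_{XY}\le I\otimes\Lambda_{n,t}G$.
\item {\bf Mass} \eqref{e_mass}. $\Tr\Lambda_{n,t}G=e^{2gnt}\Tr G$.
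\item {\bf Entropy} (Proposition~\ref{p_int}). Let $\chi(z)$ be a vector-valued polynomial with $\|\chi(z)\|\le1$ for $|z|=1$, and $\chi(e^{i\alpha})_{XY}\le I\otimes G$ for $|\alpha|\le\pi t$. If $v:=\chi(0)\ne0$, then $S(X|Y)_{v/\|v\|}\ge-\ln\Tr G-\frac1t\ln\|v\|^{-2}$.
\end{itemize}

Let $m:=\|P_{[y-1/t,\,y+1/t]}\chi\|^2\le1$. We may assume $m>0$. Put
\[
k:=\Big\lceil1+\frac12\ln\frac1m\Big\rceil,\qquad
\eta(x):=\Big(\frac{\sin(tx/k)}{tx/k}\Big)^k=\mathbb E[e^{i\beta x}],
\]
where $\beta\in[-t,t]$ is a sum of $k$ independent variables uniform on $[-t/k,t/k]$. Then $|\eta|\le1$, and
\begin{align}
\eta(x)\ge\tfrac56\quad\text{for }|x|\le\tfrac1t,\qquad\quad
x\eta(x)^2\le\tfrac kt\,e^{1-2k}\quad\text{for }x\ge\tfrac{ek}t.\label{e_eta}
\end{align}
The first bound uses $\frac{\sin a}{a}\ge1-\frac{a^2}6$, and the second uses $|\sin a|\le1$. Define
\[
\chi(z):=z^{N_n}\eta(H_n-y)\chi,\qquad v:=\chi(0)=P^{\otimes n}\eta(H_n-y)\chi,\qquad\hat v:=v/\|v\|.
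\]
The vector $\hat v$ is admissible and has its sites in $\cS^{\otimes n}$. By \eqref{e_eta} and the choice of $k$, we have $\|v\|^2\ge m/2\ge e^{1-2k}$. Splitting the spectrum of $H_n-y$ at $ek/t$ therefore gives
\begin{align}
\langle\hat v|H_n|\hat v\rangle\le y+\frac{(e+1)k}t\le y+\frac{8+2\ln\frac1m}t.\label{e_up}
\end{align}

Clearly $\|\chi(z)\|\le1$ for $|z|=1$. Since $N_n$ and $H_n$ commute,
$\chi(e^{i\alpha})=\mathbb E[e^{-i\beta y}e^{i(\alpha N_n+\beta H_n)}\chi]$.
Domination and the operator convexity of $u\mapsto|u\rangle\langle u|$ give $\chi(e^{i\alpha})_{XY}\le I\otimes\Lambda_{n,t}G_Y$ for $|\alpha|\le\pi t$. Apply the mass and entropy bounds to each of the at most two systems $Y\in\cY$. By \eqref{e_J} and \eqref{e_ideal},
\begin{align}
J(\hat v)\ge\ln M-4gnt-\frac2t\ln\frac2m.\label{e_low}
\end{align}
Combining \eqref{e_dual}, \eqref{e_up} and \eqref{e_low} yields $t(\ln M-y)\le4gnt^2+10+4\ln\frac1m$, which is the claim.\hfill$\square$

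\subsection{Proof of Theorems~\ref{t_main} and~\ref{t_ch}}
Assume $F>0$. We first find a probability vector $(p_w)$, $M$-ideal vectors $\chi_w$, and vectors $a_w$ with sites in $\cS^{\otimes n}$, such that
\begin{align}
\sum_w(a_w)_{B^nE^nZ^n}=\rho^{\otimes n},\qquad\sqrt F=\sum_w\sqrt{p_w}\,\langle\chi_w|a_w\rangle.\label{e_over}
\end{align}
Terms with $p_w=0$ are omitted from the second sum. We use the fact that applying a contraction to a traced-out system can only decrease the remaining marginal.

{\bf Entanglement.} Let $a_w:=K_w\psi^{\otimes n}$, and let $V_w$ be a Stinespring isometry of Bob's channel. Let $b_w$ be the projection of $V_wa_w$ onto $\Phi_M$, so that $F=\sum_w\|b_w\|^2$. Put
\[
p_w:=\|b_w\|^2/F,\qquad\chi_w:=V_w^\dagger b_w/\|b_w\|.
\]
Then \eqref{e_over} holds. Moreover $(b_w)_{XE^n}=\frac1MI_X\otimes(b_w)_{E^n}$ and $V_w^\dagger$ is a contraction, so $\chi_w$ is $M$-ideal.

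{\bf Key.} By monotonicity of the fidelity under dephasing of $W$, the optimal $\sigma_{WE^n}$ can be taken of the form $\sum_wp_w|w\rangle\langle w|\otimes\sigma_w$. Embed $A^n$ in a space $A'$ with $\dim A'\ge\dim E^n$. Both states in the definition of $F$ are block diagonal in $(k,k',w)$. Uhlmann's theorem, applied in each block with $k'=k$, gives vectors $\gamma_{k,w}$ on $A'B^nE^nZ^n$ with $(\gamma_{k,w})_{E^n}=\sigma_w/M$ and
\[
\sqrt F=\sum_{w,k}\sqrt{p_w}\,\big\langle\gamma_{k,w}\big|\sqrt{\Gamma_{k,w}}\otimes\sqrt{\Xi_{k|w}}\,\big|\psi^{\otimes n}\big\rangle.
\]
So \eqref{e_over} holds with
\[
a_w:=\sum_k|k\rangle_X|k\rangle_{X'}\sqrt{\Gamma_{k,w}}\,|\psi^{\otimes n}\rangle,\qquad
\chi_w:=\sum_k|k\rangle_X|k\rangle_{X'}\sqrt{\Xi_{k|w}}\,|\gamma_{k,w}\rangle.
\]
To see that $\chi_w$ is ideal, introduce a register $\hat X$ and the unit vector $\gamma:=\sum_k|k\rangle_X|k\rangle_{X'}|k\rangle_{\hat X}|\gamma_{k,w}\rangle$. The contraction $\sum_k\langle k|_{\hat X}\otimes\sqrt{\Xi_{k|w}}$, from $\hat XB^n$ to $B^n$, maps $\gamma$ to $\chi_w$. Hence $\|\chi_w\|\le1$, and
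\begin{align*}
(\chi_w)_{XE^n}&\le\gamma_{XE^n}=I_X\otimes\sigma_w/M,\\
(\chi_w)_{X\tilde XE^nZ^n}&\le\gamma_{X\tilde XE^nZ^n}\le I_X\otimes\sum_k|k\rangle\langle k|_{X'}\otimes(\gamma_{k,w})_{A'E^nZ^n}.
\end{align*}
The two operators next to $I_X$ have traces $1/M$ and $1$, as required.

{\bf Summing over windows.} Take $H$ from Proposition~\ref{p_dual}, fix $t\in(0,1)$, and put $\Delta:=\ln M-nR$. For $j\in\mathbb Z$, let $P_j$ be the projector $P_{\mathcal I}$ for $\mathcal I=[nR+\frac{2j-1}t,\,nR+\frac{2j+1}t)$. These projectors sum to $P^{\otimes n}$. Lemma~\ref{l_win} gives
\[
\|P_j\chi_w\|\le\exp\Big(\frac54-\frac{t\Delta}8+\frac j4+\frac{gt^2n}2\Big).
\]
Under $\rho^{\otimes n}$, the observable $H_n$ is a sum of independent variables in $[-g,g]$, each with mean $R$. Hoeffding's lemma and Markov's inequality give
\begin{align}
\sum_w\|P_ja_w\|^2=\Tr\rho^{\otimes n}P_j\le\exp\Big(1-2|j|+\frac{g^2t^2n}2\Big).\label{e_tail}
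\end{align}
By \eqref{e_over} and the Cauchy--Schwarz inequality,
\[
\sqrt F\le\sum_{j,w}\sqrt{p_w}\,\|P_j\chi_w\|\,\|P_ja_w\|
\le\exp\Big(\frac74-\frac{t\Delta}8+\Big(\frac g2+\frac{g^2}4\Big)t^2n\Big)\sum_je^{j/4-|j|}.
\]
The last sum is less than $e$. Rearranging,
\[
\Delta\le\frac{4b}t+(4g+2g^2)\,nt.
\]
This extends to $t=1$ by continuity. The choice $t=\min\{1,\sqrt{b/n}\}$ proves \eqref{e_main} with $C=4+4g+2g^2$.

For Theorem~\ref{t_ch}, the capacity formulas \cite{dev,cwy} state that $R$ is the supremum of $J(v)/n$ over all $n$ and all admissible unit vectors with sites in $\cS^{\otimes n}$. So $H:=RP$ is a majorant. The vectors $a_w$ and $\chi_w$ are constructed as before from Alice's chosen state. The first identity in \eqref{e_over} was needed only for the bound on $\sum_w\|P_ja_w\|^2$ in \eqref{e_tail}. That bound is now trivial, since $H_n=nR$ on $\cS^{\otimes n}$.\hfill$\square$

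\subsection{Single-letterization on Types}
\begin{lem}\label{l_sl}
Let $u$ be an admissible unit vector with sites in $\cS^{\otimes\ell}$. If $\bar u$ has $d$ distinct positive eigenvalues, then $J(u)\le\ell\phi(\bar u)$.
\end{lem}

The proof uses the notation and facts (S1)--(S4) of Section~\ref{s_types}. In brief, $L_n$ is the sum of all transpositions, $T=(T_1,\dots,T_d)$ is the type, and $\Pi_\lambda$ projects onto the highest weight vectors of type $\lambda$. Also $\Pi_\lambda^U$ is the rotation of $\Pi_\lambda$ by $U^{\otimes n}$, and $\omega_\lambda^U:=\Pi_\lambda^U/\Tr\Pi_\lambda$.

Several devices below are borrowed. Chebyshev polynomials serve as approximate ground space projectors in \cite{aklv}. Padding and shuffling are used to smooth a distribution of types in \cite{lami}. The stability of entropies under few defects is studied in \cite{renner,msr}.

\begin{proof}
If $d=1$ the claim follows from the definition of $\phi$, so let $d\ge2$. Write $\sigma:=\bar u$, and let $s=(s_1>\dots>s_d>0)$ be its spectrum. Put
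\[
n:=\ell m,\qquad n':=n+\lceil n^{0.9}\rceil,
\]
and let $m\to\infty$. We call each of the $m$ copies of $u$, with its reference, a \emph{block}. All error terms are uniform in the types and unitaries that occur. We write $|\cdot|$ for the Euclidean norm.

{\bf Step 1: Choosing a type.}
By (S1) there are $\lambda$ and $U$ with $\|\Pi_\lambda^Uu^{\otimes m}\|^2\ge(n+1)^{-d^2}$. Change the basis of $\cS$ so that $U=I$. Proposition~\ref{p_keyl} and the Hoffman--Wielandt inequality give, for large $n$,
\begin{align}
\|\sigma-\diag(\lambda/n)\|_2\le n^{-0.4},\qquad|\lambda/n-s|\le n^{-0.4}.\label{e_lam}
\end{align}

{\bf Step 2: Filtering.}
On $\cS^{\otimes n}$ consider the transposition operator with a potential depending on the type,
\[
K:=L_n-c(T)+\sum_{a=1}^d(T_a-\lambda_a)^2.
\]
It is a sum of terms acting on at most two sites. By (S4), $K\ge0$ and $K\Pi_\lambda=0$. Also $K\le\frac12n^2+dn+2n^2\le3n^2$ for large $n$.

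On a type class $\mu$ with $|\mu-\lambda|>n^{1/3}$ we have $K>n^{2/3}$. If $|\mu-\lambda|\le n^{1/3}$, then consecutive entries of $\mu$ differ by $\Omega(n)$, by \eqref{e_lam}. On such a class, \eqref{e_gap} shows that $K=|\mu-\lambda|^2$ on the range of $\Pi_\mu$, and that $K=\Omega(n)$ on its orthogonal complement. Thus the spectral projector of $K$ on $[0,n^{2/3}]$ is
\[
\Pi:=\sum_{\mu:\,|\mu-\lambda|\le n^{1/3}}\Pi_\mu.
\]

For $0<x_0<x_1$, a rescaled Chebyshev polynomial $q$ of degree $k$ satisfies $q(0)=1$ and $|q|\le2e^{-2k\sqrt{x_0/x_1}}$ on $[x_0,x_1]$. Take $[x_0,x_1]=[n^{2/3},3n^2]$ and $k=\lceil n^{3/4}\rceil$. Then
\begin{align}
\|\Pi q(K)u^{\otimes m}\|\ge(n+1)^{-d^2/2},\qquad\|(I-\Pi)q(K)u^{\otimes m}\|\le2e^{-n^{1/12}}.\label{e_filt}
\end{align}
Let $\xi$ be the normalization of $\Pi q(K)u^{\otimes m}$. It is admissible.

The vector $q(K)u^{\otimes m}$ is a sum of vectors, each equal to $u$ on all but at most $2k$ blocks. So it lies in the spectral subspace where $\sum_{j=1}^m(I-|u\rangle\langle u|_j)\le2k$. Since $k=o(m)$, the average block marginal of its normalization tends to $|u\rangle\langle u|$. By \eqref{e_filt} the same is true of $\xi$. It is also true of $O^{\otimes n}\xi$, for any unitaries $O=I+o(1)$ on $\cS$.

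Conditional entropy is subadditive over the blocks and concave. By the second expression in \eqref{e_J}, $J(O^{\otimes n}\xi)$ is therefore at least $m$ times the value of $-\sum_YS(X|Y^c)$ on the average block marginal. Continuity on a single block gives
\begin{align}
J(O^{\otimes n}\xi)\ge mJ(u)-o(n).\label{e_good}
\end{align}

{\bf Step 3: Decomposing the tensor power.}
For a unitary $U$ write $\sqrt\sigma\,U=VD$, where $V=V(U)$ is unitary and $D$ is upper triangular with positive diagonal. Take (S1) on $n'$ sites, multiply it on both sides by $\sqrt\sigma^{\,\otimes n'}$, and use (S2). This gives
\begin{align}
\sigma^{\otimes n'}=\sum_\kappa\int r(\kappa,U)\,\omega_\kappa^{V(U)}\rmd U,\qquad
r(\kappa,U):=\dim\cQ_\kappa\,\dim\cP_\kappa\prod_aD_{aa}^{2\kappa_a}.\label{e_dec}
\end{align}
Taking the trace of each term shows that $r(\kappa,U)=\dim\cQ_\kappa\Tr[\sigma^{\otimes n'}\Pi_\kappa^U]$. Let $\cG$ be the set of pairs $(\kappa,U)$ with $\|U^\dagger\sigma U-\diag(\kappa/n')\|_2\le n^{-0.4}$. By Proposition~\ref{p_keyl} and (S1), $\cG$ has probability $1-o(1)$ under $r$.

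Let $(\kappa,U)\in\cG$. Then $|\kappa/n'-s|\le n^{-0.4}$. Since $D^\dagger D=U^\dagger\sigma U$ and the Cholesky factorization is smooth near $\diag(s)$,
\begin{align}
D=\diag(\kappa/n')^{1/2}+O(n^{-0.4}).\label{e_chol}
\end{align}
This has two consequences.

First, $V^\dagger\sigma V=DD^\dagger=\diag(s)+o(1)$, while $\sigma=\diag(s)+o(1)$ by \eqref{e_lam}. As the $s_a$ are distinct, the off-diagonal entries of $V$ are $o(1)$. So $V$ is the product of a unitary $O=I+o(1)$ and a diagonal unitary, in that order. By (S2), $\omega_{\kappa'}^V=\omega_{\kappa'}^O$ for every $\kappa'$.

Second, let $e\in\mathbb Z^d$ have sum zero and $|e|\le n^{1/3}$. Then $\kappa+e$ is a partition, and
\begin{align}
r(\kappa+e,U)=(1+o(1))\,r(\kappa,U).\label{e_smooth}
\end{align}
To check this, use (S3) with $l_a=\kappa_a+d-a$. The differences $l_a-l_b$ are of order $n$, so their product changes by a factor $1+O(n^{-2/3})$. Next, $l_a!/(l_a+e_a)!=l_a^{-e_a}\exp(O(n^{-1/3}))$. What remains is $\prod_a(D_{aa}^2/l_a)^{e_a}=\prod_a(n'D_{aa}^2/l_a)^{e_a}$, which is $\exp(O(n^{1/3-0.4}))$ by \eqref{e_chol}.

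{\bf Step 4: Padding and shuffling.}
Let $(\kappa,U)\in\cG$. The integer vector $\nu:=\kappa-\lambda=(n'-n)s+O(n^{0.6})$ is positive and decreasing, so it is a partition of $n'-n$. Choose a highest weight unit vector $\zeta$ of type $\nu$ on $n'-n$ new sites.

By (S2), $\Pi_\mu\xi\otimes\zeta$ lies in the range of $\Pi_{\mu+\nu}$. Apply $O^{\otimes n'}$ to $\xi\otimes\zeta$, discard the reference, and permute the $n'$ sites uniformly at random. By (S3) and Schur's lemma, the result is exactly
\[
\Omega(\kappa,U):=\sum_\mu\|\Pi_\mu\xi\|^2\,\omega^{V(U)}_{\kappa+\mu-\lambda}.
\]
By \eqref{e_good} and the properties of $f_{n'}$,
\begin{align}
f_{n'}(\Omega(\kappa,U))\ge mJ(u)-o(n)-(n'-n)c_0=mJ(u)-o(n).\label{e_comp}
\end{align}

{\bf Step 5: Averaging.}
Let $\Omega:=\sum_\kappa\int1_\cG\,r(\kappa,U)\,\Omega(\kappa,U)\rmd U$, so that $\Tr\Omega=1-o(1)$. The superlevel sets of $f_{n'}$ are convex and finite-dimensional, so $\Omega/\Tr\Omega$ also satisfies \eqref{e_comp}. For each $\mu$, apply \eqref{e_smooth} with $e=\mu-\lambda$ and compare with \eqref{e_dec}. This gives the operator inequality
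\[
\Omega\le(1+o(1))\,\sigma^{\otimes n'}.
\]
Therefore $\sigma^{\otimes n'}$ is a mixture of $\Omega/\Tr\Omega$, with weight $1-o(1)$, and some other state. Concavity and the bound $|f_{n'}|\le n'c_0$ give $f_{n'}(\sigma^{\otimes n'})\ge mJ(u)-o(n)$. Dividing by $n'$ yields $\phi(\sigma)\ge J(u)/\ell$.
\end{proof}

\section{Appendix: Transpositions and the Dominating Semigroup}\label{s_app}
\subsection{The Transposition Operator on Types}\label{s_types}
Fix an orthonormal basis $|1\rangle,\dots,|d\rangle$ of $\cS$. On $\cS^{\otimes n}$ put $E_{ab}:=(|a\rangle\langle b|)_n$ and $T_a:=E_{aa}$. The \emph{type class} of $\mu$ is the joint eigenspace $\{T=\mu\}$. Let $L_n$ be the sum of the $\binom n2$ transpositions of two sites. It preserves each type class, where it is the generator used in \cite{liu} up to scaling and an additive constant. Define
\[
c(\mu):=\frac12\sum_a\mu_a(\mu_a+1-2a).
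\]

A \emph{highest weight vector} is one annihilated by all $E_{ab}$ with $a<b$. Schur--Weyl duality states that $\cS^{\otimes n}=\bigoplus_\lambda\cQ_\lambda\otimes\cP_\lambda$, over the partitions $\lambda$ of $n$ into at most $d$ parts. Here $\cQ_\lambda$ and $\cP_\lambda$ are irreducible under the unitary group and the symmetric group, respectively. The highest weight vectors of type $\lambda$ form the tensor product of a line in $\cQ_\lambda$ with $\cP_\lambda$. Let $\Pi_\lambda$ be the projector onto them, and $\Pi_\lambda^U:=U^{\otimes n}\Pi_\lambda(U^\dagger)^{\otimes n}$. We use the following standard facts (see \cite{fh}, and \cite{ds} for the eigenvalues of $L_n$).
\begin{itemize}
\item[(S1)] With Haar probability measure, $\sum_\lambda\dim\cQ_\lambda\int\Pi_\lambda^U\rmd U=I$. Also $\sum_\lambda\dim\cQ_\lambda\le(n+1)^{d^2}$.
\item[(S2)] If $D$ is upper triangular and invertible, then $D^{\otimes n}\Pi_\lambda=\big(\prod_aD_{aa}^{\lambda_a}\big)\Pi_\lambda$. The tensor product of highest weight vectors of types $\mu$ and $\nu$ is a highest weight vector of type $\mu+\nu$.
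\item[(S3)] The ranges of the $\Pi_\lambda$ are irreducible and pairwise inequivalent under permutations, with dimensions $\dim\cP_\lambda$. If $l_a:=\lambda_a+d-a$, then $\dim\cQ_\lambda\dim\cP_\lambda$ equals $\prod_{a<b}(l_a-l_b)^2/\prod_al_a!$ times a factor depending only on $n$ and $d$.
\item[(S4)] $L_n-c(T)=\sum_{a<b}E_{ab}^\dagger E_{ab}\ge0$, and $L_n=c(\lambda)$ on $\cQ_\lambda\otimes\cP_\lambda$. The type class of $\mu$ meets this summand only if all the partial sums $\theta_k:=\sum_{a\le k}(\lambda_a-\mu_a)$ are nonnegative. For $\mu=\lambda$ the intersection is the range of $\Pi_\lambda$.
\end{itemize}

Let $\mu$ be a partition whose type class meets the summand of some $\lambda\ne\mu$. The $\theta_k$ are then nonnegative integers, not all zero. Summation by parts gives the spectral gap used in Step 2:
\begin{align}
c(\lambda)-c(\mu)=\frac12\sum_{k<d}\theta_k(\lambda_k-\lambda_{k+1}+\mu_k-\mu_{k+1}+2)\ge\frac12\min_{k<d}(\mu_k-\mu_{k+1}).\label{e_gap}
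\end{align}

The measurement in (S1) is Keyl's \cite{keyl}. We need a version of his large deviation bound for independent blocks.

\begin{prop}\label{p_keyl}
There is $c_1=c_1(d,\ell)>0$ with the following property. If $\tau$ is a state on $\cS^{\otimes\ell}$ with average one-site marginal $\sigma$, and $n=\ell m$, then for all $\lambda$ and $U$,
\[
\Tr[\tau^{\otimes m}\Pi_\lambda^U]\le\exp\big(-c_1n\|U^\dagger\sigma U-\diag(\lambda/n)\|_2^2\big).
\]
\end{prop}
\begin{proof}
By rotating $\tau$ we may take $U=I$. Put $\Theta:=\diag(\lambda/n)-\sigma$, so that $\|\Theta\|_2\le\sqrt2$. Write $\Theta=\Upsilon+\Upsilon^\dagger$ with $\Upsilon$ upper triangular and real on the diagonal. For $\epsilon\in(0,1)$ let $D:=e^{\epsilon\Upsilon}$. By (S2),
\[
e^{\epsilon\sum_a\lambda_a\Theta_{aa}}\,\Pi_\lambda=D^{\otimes n}\Pi_\lambda(D^\dagger)^{\otimes n}\le(DD^\dagger)^{\otimes n}.
\]
Taylor expansion gives $\Tr[\tau(DD^\dagger)^{\otimes\ell}]\le1+\epsilon\ell\Tr\sigma\Theta+c_2\epsilon^2\|\Theta\|_2^2$, where $c_2$ depends only on $d$ and $\ell$. Hence $\Tr[\tau^{\otimes m}\Pi_\lambda]\le\exp(-(\epsilon n-c_2\epsilon^2m)\|\Theta\|_2^2)$. Take $\epsilon$ to be a small constant.
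\end{proof}

\subsection{The Dominating Semigroup}
Let $(U_j)$ be a basis for the operators on one site, in which each element is a tensor product of unitaries on $B$, $E$ and $Z$. Products of Weyl operators will do. Expand $H=\sum_jh_jU_j$ and $I-P=\sum_jh_j'U_j$, and put
\[
g_j:=|h_j|+\pi|h_j'|,\qquad g:=\sum_jg_j\ge\|H\|.
\]
Let $U_{j,i}$ be $U_j$ acting on site $i$. For $Y\in\cY$, it acts trivially on $X$ and factors across $Y$ and $Y^c$. Let $U_{j,i}^Y$ be its factor on $Y$. Following the construction in \cite{liu}, we replace the coefficients of the generator by nonnegative upper bounds:
\[
\tilde L_nG:=\sum_{i=1}^n\sum_jg_j\,U_{j,i}^YG\,(U_{j,i}^Y)^\dagger,\qquad\Lambda_{n,t}:=e^{gnt}e^{t\tilde L_n}.
\]
Since $\Tr\tilde L_nG=gn\Tr G$,
\begin{align}
\Tr\Lambda_{n,t}G=e^{2gnt}\Tr G.\label{e_mass}
\end{align}

Let $|\alpha|\le\pi t$ and $|\beta|\le t$. The exponential series gives $e^{i(\alpha N_n+\beta H_n)}=\sum_{\mathbf j}c_{\mathbf j}U_{\mathbf j}$, a sum over words $\mathbf j$ in the letters $U_{j,i}$. For a word of length $k$,
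\[
|c_{\mathbf j}|\le\bar c_{\mathbf j}:=\frac{t^k}{k!}\,g_{j_1}\cdots g_{j_k},\qquad\sum_{\mathbf j}\bar c_{\mathbf j}=e^{gnt}.
\]
Suppose that $\chi_{XY}\le I\otimes G$. Then $(U_{\mathbf j}\chi)_{XY}\le I\otimes U_{\mathbf j}^YG(U_{\mathbf j}^Y)^\dagger$, and the Cauchy--Schwarz inequality gives
\begin{align}
\big(e^{i(\alpha N_n+\beta H_n)}\chi\big)_{XY}\le e^{gnt}\sum_{\mathbf j}\bar c_{\mathbf j}\,(U_{\mathbf j}\chi)_{XY}\le I\otimes\Lambda_{n,t}G.\label{e_dom}
\end{align}

\subsection{From Overlap to Entropy}
The last ingredient is an interpolation argument in the manner of Stein \cite{stein}. Related arguments for quantum divergences appear in \cite{beigi}.

\begin{prop}\label{p_int}
Let $t\in(0,1)$, $G\ge0$, and let $\chi(z)$ be a polynomial with values in $X\otimes Y\otimes Y^c$. Suppose that $\|\chi(z)\|\le1$ for $|z|=1$, and that $\chi(e^{i\alpha})_{XY}\le I\otimes G$ for $|\alpha|\le\pi t$. If $v:=\chi(0)\ne0$ and $\hat v:=v/\|v\|$, then
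\[
S(X|Y)_{\hat v}\ge-\ln\Tr G-\frac1t\ln\frac1{\|v\|^2}.
\]
\end{prop}
\begin{proof}
By continuity we may assume $G>0$. Put $\tau:=I\otimes G$ and $\varrho:=\hat v_{XY}$. Powers of $\varrho$ are taken on its support. On the open unit disc define
\[
h(z):=\frac1{2\pi}\int_{-\pi t}^{\pi t}\frac{e^{i\alpha}+z}{e^{i\alpha}-z}\rmd\alpha,\qquad
\Psi(z):=\langle\hat v|\,\varrho^{h(z)/2}\tau^{-h(z)/2}\,|\chi(z)\rangle.
\]
Then $h(0)=t$ and $0<\operatorname{Re}h<1$, so $\Psi$ is bounded and analytic. The function $h$ extends continuously to the circle except at $e^{\pm i\pi t}$. Its real part is $1$ on the arc $|\alpha|<\pi t$ and $0$ on the complementary arc.

On the complementary arc both operator powers are contractions, so $|\Psi|\le1$. On the first arc write $h/2=\frac12+ix$. Identify $\hat v$ and $\chi(z)$ with matrices $\mathsf V$ and $\mathsf C$, so that $\mathsf V\mathsf V^\dagger=\varrho$ and $\mathsf C\mathsf C^\dagger\le\tau$. H\"older's inequality gives
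\[
|\Psi|=\big|\Tr[\mathsf V^\dagger\varrho^{1/2+ix}\tau^{-ix}\tau^{-1/2}\mathsf C]\big|
\le\|\mathsf V\|_2\,\|\varrho^{1/2}\|_2\,\|\tau^{-1/2}\mathsf C\|_\infty\le1.
\]
The maximum principle for bounded analytic functions permits two exceptional boundary points. Thus $|\Psi(0)|\le1$.

Let $\varrho$ and $\tau$ have eigenvalues $\varrho_i$ and $\tau_j$, with eigenvectors $x_i$ and $y_j$. By Jensen's inequality,
\[
\frac{\Psi(0)}{\|v\|}=\sum_{i,j}\varrho_i|\langle x_i|y_j\rangle|^2\Big(\frac{\varrho_i}{\tau_j}\Big)^{t/2}
\ge\exp\Big(\frac t2\Tr\varrho(\ln\varrho-\ln\tau)\Big).
\]
Finally, nonnegativity of relative entropy on $Y$ gives $\Tr\varrho(\ln\varrho-\ln\tau)\ge-S(X|Y)_{\hat v}-\ln\Tr G$.
\end{proof}

\section{Discussion}
Our method does not require a single-letter formula for the rate. It is enough that the regularized rate be dual to a sum of one-site observables, and Lemma~\ref{l_sl} provides this for one-way distillation.

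Two questions remain. The constant $C$ depends on a supergradient of $\phi$, which we cannot compute in general, so we obtain the order of the second-order term but not a dispersion. Also, our argument does not cover two-way communication. After Alice's first message the conditional state is no longer a tensor power, and the shuffling in Lemma~\ref{l_sl} cannot be repeated for Bob's reply.

\end{document}
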